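\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{st}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\s}{\mathfrak{s}}
\newenvironment{pf}[1][Proof]{\par{\it #1:}\ }{\ \ $\Box$\par\medskip}

\begin{document}

\title{The adjoint connection and foliations with trivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This note applies a connection related to the adjoint representation up to homotopy \cite{Cr, ELW} to the foliated version of the Beauville--Bogomolov decomposition, and draws some consequences for holomorphic Poisson manifolds.

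Let $\F$ be a regular holomorphic foliation with $c_1(\F)=0$ on a compact K\"ahler manifold $X$. We prove that $X$ has a finite \'etale cover $Y\times Z$ on which $\F$ becomes $TY\oplus\G$. Here $Y$ is simply connected with trivial canonical bundle, and $\G$ is a foliation on $Z$ with Hermitian flat tangent bundle (Theorem \ref{main}). This is the decomposition conjectured by Touzet (see \cite{PT, DPPT2}). It contains the conjecture of Pereira and Touzet that, if $\F$ is stable and $c_2(\F)\neq 0$, then its leaves are compact. Regularity need not even be assumed: it is enough that one leaf stays away from the singular set.

Touzet \cite{To} settled the case of codimension one. Loray, Pereira and Touzet \cite{LPT} showed that $\F$ is a direct summand of $TX$ if $K_X$ is pseudo-effective or if $\F$ has a compact leaf; the second case was developed further in \cite{DPPT1}. On projective manifolds the problem has been solved in rank two \cite{DPPT2}, in small rank when $K_X$ is pseudo-effective \cite{Dr1}, and, by H\"oring and Peternell \cite{HP}, when all symmetric powers of $\F$ are stable. Two things were missing in general. One is a complement to $\F$ when $X$ is uniruled. The other is a substitute for Berger's holonomy list, since the Hermite--Einstein connection of $\F$ is not known to be torsion free.

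For the second point we use the Lie bracket. In Crainic \cite{Cr} it is a ``non-linear connection'', which any ordinary connection corrects to a linear one, and characteristic classes are obtained by comparing the result with a metric connection. In our setting the bracket is holomorphic. The comparison then kills the Chern character, unless the holonomy algebra is $\mathfrak{sl}$ or $\mathfrak{sp}$. This combines the symmetry of the Atiyah class \cite{Ka} with the use of Bott's connection in \cite{Be2}. For the first point we work on a single leaf, where we combine the almost Ricci-flat metrics of \cite{DPS} with a heat kernel form of Guivarc'h's inequality between entropy, speed and growth \cite{Gu}. The passage from holonomy to compact leaves follows the strategy of \cite{Dr2, HP}. It uses the algebraicity criteria of \cite{CP, Dr2} and, when $X$ is not projective, their extension by Ou \cite{Ou}.

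\section*{Polyvector fields and laminations}

Throughout, $(X,\kappa)$ is a connected compact K\"ahler manifold of dimension $n$, and Chern classes are real. A line bundle $M$ with $c_1(M)=0$ has a flat Hermitian metric, and holomorphic $M$-valued forms are closed for its connection.

The map $u\mapsto u^{\flat}=i_u\kappa$ extends to an algebra isomorphism from polyvectors of type $(s,0)$ to forms of type $(0,s)$. For an $s$-vector $w$ and $k\geq s$,
\begin{equation}\label{contr}
i_w\kappa^k=\pm\frac{k!}{(k-s)!}\, w^{\flat}\wedge\kappa^{k-s}\ .
\end{equation}
A section $w\in H^0(X,\Lambda^sTX\otimes M)$ gives a $\dbar$-closed form, hence a class $[w^{\flat}]\in H^s(X,M)$. The following is standard (compare \cite{LPT}).

\begin{lem}\label{hodge} If $c_1(M)=0$ and $[w^{\flat}]\neq 0$, then $\sigma(w)=1$ for some $\sigma\in H^0(X,\Omega^s_X\otimes M^*)$.
\end{lem}

\begin{pf} The harmonic representative of $[w^{\flat}]$ is the conjugate of a holomorphic $M^*$-valued $s$-form $\sigma$. The $L^2$-product of $w^{\flat}$ with $\bar\sigma$ is non-zero, and their pointwise product is a constant multiple of $\sigma(w)$. So the holomorphic function $\sigma(w)$ is a non-zero constant.
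\end{pf}

We will detect $[w^{\flat}]$ on one leaf. We say that a complete K\"ahler manifold has {\it bounded geometry} if each point is the center of a holomorphic coordinate ball of fixed radius, in which the metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives of each order.

\begin{lem}\label{amen} Let $(L,\kappa)$ be a connected complete K\"ahler manifold of dimension $s\geq 1$, with bounded geometry. Assume that $\Ric(\kappa)=i\partial\dbar f$, where $f$ and all its derivatives are bounded. Then $\kappa^s$ is not the differential of a bounded form.
\end{lem}

\begin{pf} Integrals and norms refer to $\kappa$. Put $\Delta=\tr_{\kappa}\,i\partial\dbar$, fix $o\in L$, and let $k_t=k_t(o,\cdot)$ be the heat kernel of $\Delta$. By bounded geometry $\int k_t=1$, and $k_t$ and its derivatives have Gaussian decay. This justifies the integrations by parts below. For $t\geq 1$ the Li--Yau inequality \cite{LY} reads $|dk_t|^2/k_t\leq C'\partial_tk_t+Ck_t$. Integrating, we get
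\begin{equation}\label{fisher}
\int \frac{|dk_t|^2}{k_t}\leq C \qquad (t\geq 1)\ .
\end{equation}
Assume that $\kappa^s=d\gamma$ with $\gamma$ bounded. For compactly supported $\chi$, Stokes' formula gives $\|\chi\|_2^2\leq C\|\chi\|_2\|d\chi\|_2$. Hence the spectrum of $-\Delta$ is bounded below by some $\lambda>0$. The norms $\|k_1(y,\cdot)\|_2$ are bounded uniformly in $y$, so the semigroup property gives
\begin{equation}\label{decay}
\sup_L k_t\leq Ce^{-\lambda t}\qquad (t\geq 2)\ .
\end{equation}

Let $\epsilon>0$. In what follows only the constants $C_{\epsilon}$ depend on $\epsilon$. By the theorem of Cheng and Yau \cite{CY} for manifolds of bounded geometry, there is a bounded smooth function $\varphi$ such that $g=\kappa+i\partial\dbar\varphi$ is a K\"ahler metric uniformly equivalent to $\kappa$ and
\[ g^s=e^{\epsilon\varphi+f}\kappa^s\ . \]
Then $\Ric(g)=-\epsilon g+\epsilon\kappa\geq-\epsilon g$. Let $\rho$ be the $g$-distance to $o$. By Bishop's comparison theorem there is a constant $c=c(s)$ such that
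\begin{equation}\label{growth}
\mathrm{vol}_{\kappa}\{\rho\leq r\}\leq C_{\epsilon}\,e^{c\sqrt{\epsilon}\,r}\ .
\end{equation}

We have no pointwise bound on $g$ that is independent of $\epsilon$, but we do have one on average. Indeed $\tr_{\kappa}g=s+\Delta\varphi$, hence
\begin{equation}\label{average}
\int_1^T\!\Big(\int (\tr_{\kappa}g)\,k_t\Big)dt= s(T-1)+\int\varphi k_T-\int\varphi k_1\leq sT+C_{\epsilon}\ .
\end{equation}
The function $\rho$ is Lipschitz, with $|d\rho|^2\leq \tr_{\kappa}g$ almost everywhere. Integration by parts, the Cauchy--Schwarz inequality and (\ref{fisher}) give
\[ \frac{d}{dt}\int\rho\, k_t\leq C\int|d\rho|\,|dk_t|\leq C\Big(\int(\tr_{\kappa}g)\,k_t\Big)^{1/2}\qquad (t\geq 1)\ . \]
With (\ref{average}) this yields $\int\rho\,k_T\leq C_{\epsilon}+C\sqrt{T}\sqrt{sT+C_{\epsilon}}$. So there is a constant $C_1$, independent of $\epsilon$, such that $\int\rho\,k_T\leq C_1T$ for all large $T$. At least half of the mass of $k_T$ then lies in $\{\rho\leq 2C_1T\}$, and (\ref{decay}), (\ref{growth}) imply
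\[ \frac12\leq C_{\epsilon}\exp\big((2cC_1\sqrt{\epsilon}-\lambda)T\big)\ . \]
Choosing $\epsilon$ small and letting $T\to\infty$, we reach a contradiction.
\end{pf}

A {\it lamination} of $w\in H^0(X,\Lambda^sTX\otimes M)$ will mean a non-empty compact set $\Sigma\subset X$ on which $w$ has no zeros, with the following property. Each point of $\Sigma$ has a holomorphic chart $\mathbb{D}^s\times\mathbb{D}^{n-s}$ in which $\Sigma$ is a union of plaques $\mathbb{D}^s\times\{y\}$, and $w$ is tangent to these plaques.

\begin{prop}\label{lam} If $c_1(M)=0$, $s\geq 1$ and $w$ has a lamination, then $[w^{\flat}]\neq 0$. In particular $w$ has no zeros on $X$.
\end{prop}

\begin{pf} Let $L$ be a leaf of $\Sigma$, with its manifold topology. Since $\Sigma$ is compact, $(L,\kappa|_L)$ is complete and has bounded geometry. On $L$, the section $w$ is a holomorphic frame of $K_L^{-1}\otimes M$. Hence $\Ric(\kappa|_L)=i\partial\dbar f$, where $f=-\log|w|^2$ is smooth near $\Sigma$. The dual frame $\Omega$ is a bounded holomorphic $M^*$-valued $s$-form on $L$, and $\Omega\wedge w^{\flat}$ is a non-zero constant multiple of $\kappa^s|_L$. If $w^{\flat}=\dbar\gamma$ on $X$, then $\Omega\wedge w^{\flat}=\pm d(\Omega\wedge\gamma)$ on $L$, which Lemma \ref{amen} forbids. The last assertion follows from Lemma \ref{hodge}.
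\end{pf}

\section*{Splitting the tangent bundle}

By a {\it foliation} we mean a saturated involutive subsheaf $\F\subset TX$. Its singular set is the locus where it is not a subbundle, and its leaves are those of its regular part. Any saturated subsheaf $V\subset TX$ of rank $s$ defines a section
\[ w_V\in H^0(X,\Lambda^sTX\otimes\det V^*)\ . \]

\begin{lem}\label{split} Let $V\subset TX$ be saturated of rank $s$, with $c_1(V)=0$.
\begin{enumerate}[(i)]
\item If $[w_V^{\flat}]\neq0$, then $V$ is a subbundle and a direct summand of $TX$.
\item If $TX=V\oplus N$, then $N$ is involutive.
\item If $[w_V^{\flat}]\neq 0$, then $[w_W^{\flat}]\neq 0$ for all saturated $W\subset V$ with $c_1(W)=0$.
\end{enumerate}
\end{lem}

\begin{pf} (i) Choose $\sigma$ with $\sigma(w_V)=1$. Then $w_V$ is decomposable and nowhere zero, so $V$ is a subbundle. For $u\in TX$ there is a unique $\pr(u)\in V$ such that $i_u\sigma$ and $i_{\pr(u)}\sigma$ agree on $\Lambda^{s-1}V$. This defines a holomorphic projection onto $V$.

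(ii) The $s$-th exterior power of the projection onto $V$ is a holomorphic $\det V$-valued $s$-form. It is closed, and its kernel is $N$.

(iii) Let $r$ be the rank of $W$, and put $w=w_W$ and $k=n-s+r$. With $\sigma$ as in (i), $\eta=i_w\sigma$ is a non-zero holomorphic $(s-r)$-form with values in a flat line bundle. Forms of holomorphic degree $n+1$ vanish, so we can move the $r$ contractions one at a time and obtain
\[ \eta\wedge\kappa^k=\pm\,\sigma\wedge i_w\kappa^k\ . \]
If $w^{\flat}$ were $\dbar$-exact, so would be the right hand side, by (\ref{contr}). Then $\int_X\eta\wedge\bar\eta\wedge\kappa^k=0$, which forces $\eta=0$.
\end{pf}

We now recall the two algebraicity criteria that we need. They are proved in \cite{CP, Dr2} for projective manifolds and in \cite{Ou} for compact K\"ahler manifolds. A class $\alpha\in H^{n-1,n-1}(X,\mathbb{R})$ is {\it movable} if it is non-negative on all pseudo-effective classes. For a vector bundle $V$ we denote by $P(V)$ the bundle of lines in $V$.
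\begin{enumerate}[(a)]
\item If $V$ is a regular foliation and $\mathcal{O}_{P(V)}(1)$ is not pseudo-effective, then $V$ is the foliation by the fibers of a meromorphic map.
\item If a foliation has a subsheaf of positive slope for a movable class $\alpha$, then its maximal $\alpha$-destabilizing subsheaf is a foliation whose general leaf is open in a compact rationally connected subvariety.
\end{enumerate}

\begin{st}\label{poly} Let $\F$ be a foliation with $c_1(\F)=0$, and assume that the closure of some leaf does not meet the singular set. Then:
\begin{enumerate}[(i)]
\item $\F$ is regular, and is a direct summand of $TX$.
\item Any saturated $V\subset\F$ with $c_1(V)\cdot[\kappa]^{n-1}\geq 0$ has $c_1(V)=0$, is an involutive subbundle, and has an involutive complement in $TX$.
\end{enumerate}
In particular $\F$ is polystable.
\end{st}

\begin{pf} The closure of the leaf is a lamination of $w_{\F}$. By Proposition \ref{lam}, $[w_{\F}^{\flat}]\neq0$, and Lemma \ref{split} gives $TX=\F\oplus N$.

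We claim that $\det V^*$ is pseudo-effective for every saturated $V\subset\F$. Otherwise $V$ has positive slope for some movable class. By (b), a very general point of $X$ then lies on a rational curve tangent to $\F$. Such a curve is free, so $TX$ has degree at least $2$ on it. But $\F$ has degree zero on the curve, and so does $TX/\F$, which carries Bott's connection along it. This proves the claim.

Let $V$ be as in (ii). A closed positive current in $-c_1(V)$ has non-positive mass, so $c_1(V)=0$. By Lemma \ref{split}, $V$ is a subbundle with an involutive complement in $TX$. Intersecting this complement with $\F$ gives $\F=V\oplus V'$ with $c_1(V')=0$. Being a complement of $V'$, the bundle $V\oplus N$ is involutive. Hence so is $V=\F\cap(V\oplus N)$.
\end{pf}

\section*{The adjoint connection and holonomy}

Let $TX=V\oplus N$ be a holomorphic splitting, with projection $\pr$ onto $V$. For vector fields $u$ of type $(1,0)$ and sections $v$ of $V$, put
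\[ \nabla^{ad}_u v=\pr[u,v]\ . \]
This operator satisfies the Leibniz rule in $v$, whereas
\[ \nabla^{ad}_{fu}v=f\nabla^{ad}_uv-v(f)\,\pr(u)\ . \]
It is therefore a non-linear connection in the sense of \cite{Cr}. If $V$ is involutive and $u$ is tangent to $V$, it is the component on $V$ of the adjoint representation of the Lie algebroid $V$. As in \cite[Proposition 2]{Cr}, any connection $D$ on $V$ corrects it to a linear one,
\[ \check{D}_uv=\nabla^{ad}_uv+D_v(\pr\, u)\ . \]
Hence $\tau=D^{1,0}-\check D$ is a smooth section of $\Omega^1_X\otimes\End(V)$.

We apply this to the Chern connection $D$ of a Hermitian metric. We view its curvature $R$ as a $(0,1)$-form with values in $\Omega^1_X\otimes\End(V)$, so that $\dbar(D_uv)=R(u)v$ for holomorphic $u$ and $v$. For such $u$ and $v$ the section $\nabla^{ad}_uv$ is holomorphic, and we obtain
\begin{equation}\label{key}
\dbar\tau=\Phi(R)\ ,\qquad\text{where}\quad \Phi(A)(u)v=A(u)v-A(v)\,\pr(u)\ .
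\end{equation}
Recall that the {\it first prolongation} $\s^{(1)}$ of a Lie algebra $\s\subset\mathfrak{gl}(m,\mathbb{C})$ is the space of linear maps $A:\mathbb{C}^m\to\s$ with $A(u)v=A(v)u$.

\begin{lem}\label{prol} Assume that $R\wedge\kappa^{n-1}=0$, and that $R$ takes values in a parallel bundle of Lie subalgebras $\s_V\subset\End(V)$ with fiber $\s$. If $\s^{(1)}=0$, then $R=0$.
\end{lem}

\begin{pf} We may assume $n\geq 2$. The map $\Phi$ respects the splitting $\Omega^1_X=V^*\oplus N^*$. On $N^*\otimes\s_V$ it is induced by the inclusion $\s_V\subset\End(V)$. On $V^*\otimes\s_V$ it is the antisymmetrization, which is injective because $\s^{(1)}=0$. The inclusion and the antisymmetrization are parallel maps, so their orthogonal left inverses are parallel, hence holomorphic. Thus the restriction of $\Phi$ to $\Omega_X^1\otimes\s_V$ has a holomorphic left inverse $\Psi$, and (\ref{key}) gives $R=\dbar(\Psi\tau)$.

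It follows that the Chern character form $\tr(R\wedge R)$ is $\dbar$-exact, so $\int_X\tr(R\wedge R)\wedge\kappa^{n-2}=0$. Since $R\wedge\kappa^{n-1}=0$, this integral is a non-zero multiple of $\|R\|_2^2$.
\end{pf}

The irreducible Lie algebras $\s\subset\mathfrak{gl}(m,\mathbb{C})$ with $\s^{(1)}\neq0$ were classified by E. Cartan and by Kobayashi and Nagano \cite{KN}. Apart from $\mathfrak{sl}(m,\mathbb{C})$ and the symplectic algebra of $\mathbb{C}^m$, they all contain the identity matrix.

\begin{st}\label{hol} Let $\F$ be as in Theorem \ref{poly}. After a finite \'etale cover, $\F$ is a direct sum of Hermite--Einstein bundles $V$ of degree zero, each of which is either flat or has restricted holonomy $SU(m)$ or $Sp(m/2)$, where $m=\mathrm{rank}\,V\geq2$.
\end{st}

\begin{pf} Being polystable, $\F$ has a Hermite--Einstein metric \cite{UY}. Let $K$ be the closure of its holonomy group in the unitary group. After a finite \'etale cover we may assume that $K$ is connected. Decompose $\F$ into $K$-irreducible parallel summands. These are Hermite--Einstein of degree zero.

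Let $V$ be a non-flat summand, and let $\mathfrak{k}$ be the Lie algebra of the image of $K$ in $U(m)$. By Theorem \ref{poly}, $c_1(V)=0$, so the harmonic form $\tr R$ vanishes. The center of $\mathfrak{k}$ consists of scalars. Hence the semisimple algebra $\s=[\mathfrak{k},\mathfrak{k}]\otimes\mathbb{C}$ acts irreducibly, and $R$ takes values in $\s_V$. Lemma \ref{prol} shows that $\s^{(1)}\neq0$, so $\s$ is the special linear or the symplectic algebra. The Lie algebra of the restricted holonomy group is a non-zero ideal of $\mathfrak{k}$ consisting of traceless matrices. It is therefore equal to the simple algebra $[\mathfrak{k},\mathfrak{k}]$.
\end{pf}

\section*{The decomposition}

For projective manifolds the next lemma follows from \cite{HP}. We give a direct proof, which does not restrict to curves and so applies to K\"ahler manifolds.

\begin{lem}\label{psef} Let $V$ be a Hermite--Einstein bundle of degree zero and rank $m\geq2$. If its holonomy group is transitive on the lines in a fiber, then $\mathcal{O}_{P(V)}(1)$ is not pseudo-effective.
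\end{lem}

\begin{pf} The Chern connection splits the tangent bundle of $P(V)$ into a vertical and a horizontal part. Accordingly, the Chern form of $\mathcal{O}(1)$ is $\Theta=\Theta_v+\Theta_h$. Here $\Theta_v$ is the Fubini--Study form of the fibers, and $\Theta_h$ is a multiple of $\langle Re,e\rangle$ at the line spanned by a unit vector $e$. Since $\Theta_h\wedge\kappa^{n-1}=0$, the closed form
\[ \Xi=\Theta^{m-1}\wedge\kappa^{n-1}=\Theta_v^{m-1}\wedge\kappa^{n-1} \]
satisfies $\Theta\wedge\Xi=0$.

Suppose that $S$ is a closed positive current cohomologous to $\Theta$. The positive measure $S\wedge\Xi$ has mass zero, and it is a multiple of the horizontal trace of $S$. By the Cauchy--Schwarz inequality, $i_{\xi}S=0$ for the horizontal lift $\xi$ of any real vector field on $X$. As $S$ is closed, the flows of these lifts preserve $S$. Hence $i_{\psi_*\xi}S=0$ for every composition $\psi$ of such flows.

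By hypothesis any two points of $P(V)$ are joined by a horizontal curve, so the flows have a single orbit. By the orbit theorem \cite{Su}, the fields $\psi_*\xi$ span the tangent space at every point. Thus $S=0$. This is impossible, since $\mathcal{O}(1)$ is ample on the fibers.
\end{pf}

The following suspension argument is classical (compare \cite{DPPT1}).

\begin{lem}\label{product} Let $TX=V\oplus N$, with $V$ and $N$ involutive and $c_1(V)=0$. Assume that $V$ is Hermite--Einstein of rank $m\geq 2$, with restricted holonomy $SU(m)$ or $Sp(m/2)$. Then $X$ has a finite \'etale cover $Y\times B$, with $Y$ simply connected, on which $V$ becomes $TY$.
\end{lem}

\begin{pf} Both groups are transitive on lines. By Lemma \ref{psef} and (a), $V$ is induced by a meromorphic map. The closure of a general leaf is then an irreducible $m$-dimensional subvariety tangent to $V$. As $V$ is regular, this subvariety is locally a finite union of plaques, so it is the leaf itself. The holonomy of this leaf is trivial, because the meromorphic map is injective on a small general transversal. On a compact K\"ahler manifold, one compact leaf with finite holonomy forces all leaves to be compact with finite holonomy \cite{Pe}.

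By Reeb stability, every leaf has a saturated neighborhood with a finite \'etale Galois cover that fibers properly over a ball $U$. The fibers are the holonomy covers of the leaves. The foliation $N$ is a flat holomorphic connection on this fibration, and so identifies it with a product $L\times U$. Since $X$ is connected, the same compact manifold $L$ occurs for all leaves.

The balls $U$ are charts for the set of all holonomy coverings $\phi:L\to X$ of leaves. Let $B$ be a connected component of this manifold, and let $\Lambda\subset\Aut(L)$ be its stabilizer. By the local description, the evaluation map $L\times B\to X$ is a Galois covering with group $\Lambda$, and it pulls $V$ back to $TL$.

The K\"ahler class $\phi^*[\kappa]$ does not depend on $\phi\in B$, so $\Lambda$ preserves it. Hence $\Lambda_0=\Lambda\cap\Aut^0(L)$ has finite index in $\Lambda$ \cite{Fu}. Since $c_1(L)=0$, the group $\Aut^0(L)$ is a torus. Every holomorphic vector field on $L$ therefore defines a section of $V$ on the finite cover $(L\times B)/\Lambda_0$ of $X$. Such a section is parallel by Bochner's formula, and the assumption on the holonomy makes it zero. So $\Aut^0(L)$ is trivial, and $L\times B\to X$ is finite.

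For the same reason, no finite \'etale cover of $L$ has a non-zero holomorphic vector field. By the Beauville--Bogomolov theorem \cite{Be1}, $\pi_1(L)$ is finite, and we take for $Y$ the universal cover of $L$.
\end{pf}

\begin{st}\label{main} Let $\F$ be a foliation with $c_1(\F)=0$ on a compact K\"ahler manifold $X$. Assume that $\F$ is regular or, more generally, that the closure of some leaf does not meet the singular set. Then $\F$ is regular, and there is a finite \'etale cover $Y\times Z\to X$ such that:
\begin{enumerate}[(i)]
\item $Y$ is simply connected, with trivial canonical bundle;
\item the pull-back of $\F$ is $TY\oplus\G$, where $\G$ is a regular foliation on $Z$ with Hermitian flat tangent bundle;
\item $\G$ has an involutive complement in $TZ$.
\end{enumerate}
\end{st}

\begin{pf} Regularity is part of Theorem \ref{poly}. We use induction on the rank of $\F$, and pass to the cover given by Theorem \ref{hol}. If all the summands are flat, we take $Y$ to be a point.

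Otherwise let $V$ be a non-flat summand. By Theorem \ref{poly} it satisfies the hypotheses of Lemma \ref{product}, so we may assume that $X=Y_1\times B$ and $V=TY_1$. Here $Y_1$ is simply connected with $c_1(Y_1)=0$, so its canonical bundle is trivial. Since $\F$ is involutive and contains $TY_1$, it is the inverse image of a regular foliation on $B$. This foliation has smaller rank and vanishing first Chern class, and the induction hypothesis applies to it. Finally, (iii) is Theorem \ref{poly} for $\G$.
\end{pf}

\begin{cor} Let $\F$ be a regular foliation with $c_1(\F)=0$ on a compact K\"ahler manifold.
\begin{enumerate}[(i)]
\item If $\F$ is stable and $c_2(\F)\neq0$, then all its leaves are compact, with finite fundamental group.
\item The line bundle $\det\F$ has finite order.
\end{enumerate}
\end{cor}

\begin{pf} (i) Replacing $Z$ by a finite cover, we may assume that $Y\times Z\to X$ is Galois. A deck transformation sends a slice $Y\times\{z\}$ to a compact simply connected submanifold $Y'$ tangent to $\F$. The flat bundle $\G$ is trivial on $Y'$, and $Y'$ has no non-zero holomorphic $1$-forms, so the projection $TY'\to\G$ vanishes. Hence $TY$ descends to a subbundle of $\F$ with $c_1=0$. It is non-zero because $c_2(\F)\neq 0$, so by stability it equals $\F$.

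(ii) By Theorem \ref{main} it suffices to treat regular foliations with Hermitian flat tangent bundle. For these the statement is proved in \cite{DPPT2}.
\end{pf}

Note that Theorem \ref{main} also rules out exceptional minimal sets: if $c_1(\F)=0$ and $\F$ does have singularities, then every leaf accumulates on them.

\section*{Application to Poisson manifolds}

Let $\pi$ be a holomorphic Poisson structure on $X$. Its powers trivialize the canonical bundles of the symplectic leaves, so the previous sections apply. It is known that algebraic leaves with small boundary, and certain invariant positive currents, force $X$ to carry holomorphic forms \cite{DPPT1, DPPT3}. With Proposition \ref{lam} we can treat arbitrary leaves, and we need no invariant current.

\begin{st} Let $\pi$ be a holomorphic Poisson structure on a connected compact K\"ahler manifold $X$.
\begin{enumerate}[(i)]
\item The closure of every symplectic leaf, in the usual topology, contains a point where the rank of $\pi$ attains its minimum over $X$.
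\item If $H^2(X,\mathcal{O}_X)=0$ (e.g.\ if $X$ is Fano), then the closure of every symplectic leaf contains a zero of $\pi$.
\item If $\pi$ has constant rank, then $(X,\pi)$ has a finite \'etale cover which is a Poisson product $(Y,\pi_Y)\times(Z,\pi_Z)$. Here $Y$ is simply connected and symplectic, and the symplectic foliation of $Z$ has Hermitian flat tangent bundle.
\end{enumerate}
\end{st}

\begin{pf} The closure of a leaf is a union of leaves. Let $2k$ be the least rank of $\pi$ on it, and let $\Sigma$ be the compact subset of the closure where this rank is attained. For (i) and (ii) we may assume $k>0$. Near a point of $\Sigma$, Weinstein's theorem \cite{We} writes $\pi$ as the product of a symplectic structure on $\mathbb{D}^{2k}$ and a transverse Poisson structure. The points of rank $2k$ form the plaques $\mathbb{D}^{2k}\times\{y\}$ with $y$ a zero of the transverse structure. Hence $\Sigma$ is a lamination of $\pi^k$.

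By Proposition \ref{lam}, $\pi^k$ has no zeros on $X$, which proves (i). Moreover $[\pi^{\flat}]^k=[(\pi^k)^{\flat}]\neq0$. So $k>0$ forces $H^2(X,\mathcal{O}_X)\neq0$, which proves (ii).

For (iii) we apply Theorem \ref{main} to the symplectic foliation. Since $H^0(Y,TY)=0$, the K\"unneth formula gives $\pi=\pi_Y+\pi_Z$, and these bivectors have images $TY$ and $\G$.
\end{pf}

\end{document}
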